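\documentclass[12pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}{Construction}

\begin{document}

\title{\textbf{Bounds on the Size\\ of Quantum Mass Production Circuits}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{mass production circuit} for an $n$-qubit unitary $U$ applies $U$ exactly to each of $r$ separate registers, using one-qubit gates, CNOT gates and clean ancillas. A single copy needs $\Theta(4^n)$ gates in the worst case. Kretschmer showed that $r=2^{o(n/\log n)}$ copies need no more. He asked what happens for larger $r$, and in particular whether the cost per copy becomes polynomial in $n$, as it does for Boolean functions.

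We prove that it does: the amortized cost of every unitary is $O(n^9)$. We also prove that $O(4^n)$ gates suffice for $2^{\gamma n}$ copies of any unitary, for every fixed $\gamma<3/2$. For states and diagonal unitaries, $O(2^n)$ gates suffice for $2^{\gamma n}$ copies for every fixed $\gamma<1$, and this range of $\gamma$ is best possible. The constructions use batch codes over the integers, block Givens rotations, and an exact form of a recent dimension reduction for unitary synthesis.
\end{abstract}

\section{Introduction}

\subsection{General Background}

Solving many instances of a problem together can be much cheaper than solving them one by one. Uhlig~\cite{Uhl74} proved that any Boolean function of $n$ variables can be evaluated on $2^{o(n/\log n)}$ unrelated inputs with $O(2^n/n)$ gates, which is the worst-case cost of one evaluation. This effect is called \emph{mass production}. As the number of inputs tends to infinity, the cost per input drops to a polynomial in $n$~\cite{Pau76,Alb89}.

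Kretschmer~\cite{Kre23} proved the analogue of Uhlig's theorem for quantum states and unitaries, in the same range $r=2^{o(n/\log n)}$. He left larger values of $r$ open, and asked whether the polynomial bound on the amortized cost carries over to quantum circuits. There are two obstacles. A classical circuit serves equal requests by copying one answer, but an arbitrary phase cannot be copied. Moreover, a general unitary is not a table lookup. The decomposition used in~\cite{Kre23} has about $2^n$ layers, each acting on every copy, so it costs $\Omega(2^n)$ gates per copy however well the layers are shared.

Two later works are closest to ours. Huggins, Khattar, and Wiebe~\cite{HKW25} applied Uhlig's recursion to coherent lookups of Boolean data. One version of a manuscript by Sun~\cite{Sun26} approximates $U^{\otimes r}$ with $\widetilde O(4^n+r2^n)$ Clifford+$T$ gates, given a phase-gradient state. This reaches $r=2^n$ up to logarithmic factors, and it is the largest range we know of in the literature. Parallel lookups by sorting networks appear already in~\cite{BBG13}.

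A related line of work concerns a single copy of $U$. Liu et al.~\cite{Liu26} and Berry et al.~\cite{BRSL26} lowered the $T$-count of approximate synthesis by multiplying block-sparse factors that are close to the identity. OpenAI~\cite{OAI26} showed that any unitary can be approximated to constant error in polynomial time with a suitable Boolean oracle; see also~\cite{LQ26}. We use ideas from these papers, and we identify them where they occur. Errors accumulate over the $r$ copies, so constant accuracy does not suffice for mass production. All our circuits are exact.

\subsection{General Description of the Problem}

We work in the model of~\cite{Kre23}. The \emph{elementary gates} are CNOT and all one-qubit gates. A \emph{circuit} consists of elementary gates, and may use any number of ancillas that start and end in $\ket0$. Its \emph{size} is the number of its gates. Let $MU(n,r)$ be the least size that suffices to implement $U^{\otimes r}$ exactly for every $n$-qubit unitary $U$. Define $MD(n,r)$ in the same way for diagonal unitaries, and $MS(n,r)$ for the preparation of $\ket\psi^{\otimes r}$.

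Throughout, $N=2^n$, logarithms are binary, and $\|\cdot\|$ and $\|\cdot\|_F$ are the operator and Frobenius norms. A \emph{contraction} is a matrix of operator norm at most one. A \emph{multiplexor} with $h$ select qubits and $j$ data qubits is a unitary $\sum_{y\in\{0,1\}^h}\ket y\bra y\otimes G_y$, whose \emph{blocks} $G_y$ act on $j$ qubits.

It is convenient to separate the part of a circuit that can be shared between copies from the part that cannot. A \emph{program} is a circuit in which any diagonal unitary, on any number $w$ of qubits, is also allowed as a gate. Its \emph{length} is the number of its gates, its \emph{volume} is the sum of $2^w$ over these diagonal gates, and its \emph{width} is the number of its qubits. Roughly, we will pay for the volume once and for the length $r$ times.

\subsection{Basic Results}

The known results that we need are collected first.

\begin{lemma}\label{lem:known}
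$~$
\begin{enumerate}
\item $MD(n,1)$ and $MS(n,1)$ are $O(N)$, and $MU(n,1)=O(N^2)$~\cite{SBM06}.
\item A multiplexor with $j$ data qubits is a product of $2^j-1$ multiplexors on the same qubits, each having one data qubit~\cite{SBM06}.
\item There is a Boolean circuit of size $O(T+t\log^3T)$ that maps a string $z$ of $T$ bits and $t$ indices $a_1,\dots,a_t$ to $(z_{a_1},\dots,z_{a_t})$~\cite{HR24}.
\item There is a sorting network for $t$ items with $O(t\log t)$ comparators~\cite{AKS83}.
\item If $U$ is Haar distributed in the unitary group $\mathrm U(N)$ and a real function $f$ is $L$-Lipschitz in the Frobenius norm, then $\Pr[f(U)\ge\E f(U)+t]\le e^{-Nt^2/(12L^2)}$ for $t>0$~\cite{MM13}.
\end{enumerate}
\end{lemma}

The usual parameter count gives the following lower bounds.

\begin{theorem}\label{thm:lower}
$MD(n,r)$ and $MS(n,r)$ are $\Omega(N+rn)$, and $MU(n,r)=\Omega(N^2+rn)$.
\end{theorem}
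\begin{IEEEproof}
Circuits of size $g$ have finitely many layouts, each with at most $4g$ real parameters. The operators they implement therefore lie in a semialgebraic set of dimension at most $4g$. The map $U\mapsto U^{\otimes r}$ is finite-to-one, so $4\,MU(n,r)\ge N^2$. States and diagonal unitaries are treated in the same way. Finally, if the target is a tensor product of nontrivial one-qubit targets, then each of the $rn$ qubits must be touched by a gate.
\end{IEEEproof}

The next two lemmas are standard. The second is oblivious amplitude amplification~\cite{BCC14}.

\begin{lemma}\label{lem:programs}
Consider multiplexors with $h$ select qubits and $j\ge1$ data qubits.
\begin{enumerate}
\item Each of them has a program of length $O(2^j)$ and volume $O(2^{h+2j})$.
\item Given states $\ket{\psi_y}$, there is one with $G_y\ket0=\ket{\psi_y}$ that has a program of length $O(j)$ and volume $O(2^{h+j})$. We may take $G_y=I$ whenever $\ket{\psi_y}=\ket0$.
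\item If all blocks are permutation matrices, then there is a program of length $O(j)$ with $j$ ancillas.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Every one-qubit gate has the form $D_1HD_2HD_3$, where the $D_i$ are diagonal and $H$ is the Hadamard gate. This proves 1) for $j=1$, and Lemma~\ref{lem:known}(2) gives the general case. For 2), prepare the data qubits in order, each by a one-qubit gate selected by $y$ and the preceding data qubits. The volumes form a geometric series. For 3), write $\pi_y(x)$ into the ancillas bit by bit, erase $x$ bit by bit using $\pi_y^{-1}$, and swap the two registers.
\end{IEEEproof}

\begin{lemma}\label{lem:oaa}
Let $Q$ and $V$ be unitaries with $(I\otimes\bra{0^a})Q(I\otimes\ket{0^a})=V/2$. Then $V$ is implemented exactly by two uses of $Q$, one use of $Q^\dagger$, and $O(a)$ elementary gates and ancillas.
\end{lemma}
\begin{IEEEproof}
Put $\Pi=I\otimes\ket{0^a}\bra{0^a}$ and $A=\Pi Q\Pi$. The unitary $Q'=-Q(I-2\Pi)Q^\dagger(I-2\Pi)Q$ satisfies $\Pi Q'\Pi=3A-4AA^\dagger A=V\otimes\ket{0^a}\bra{0^a}$. Since $V$ preserves norms, the ancillas return to zero.
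\end{IEEEproof}

\subsection{Our Contribution and Outline}

In Section~\ref{sec:diag} we mass-produce diagonal unitaries, and hence states and arbitrary programs. In Section~\ref{sec:general} we give every unitary a program of volume $O(N^2)$ and length $O(n\sqrt N)$. It follows that far more than $N$ copies can be made at the worst-case cost of one. In Section~\ref{sec:amortized} we give every unitary a program of polynomial length and width, which answers the question on the amortized cost. Section~\ref{sec:conclude} lists what remains open. Table~\ref{tab:summary} compares the bounds.

\begin{table}[!h]
\centering
\caption{Exact mass production ($\gamma$ is fixed)}\label{tab:summary}
\begin{tabular}{|l|c|c|c|}
\hline
 & \cite{Kre23} & This paper & Limit from Theorem~\ref{thm:lower}\\\hline
Copies of a state in size $O(N)$ & $2^{o(n/\log n)}$ & $N^\gamma$, $\gamma<1$ & $O(N/n)$\\\hline
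Copies of a unitary in size $O(N^2)$ & $2^{o(n/\log n)}$ & $N^\gamma$, $\gamma<3/2$ & $O(N^2/n)$\\\hline
Amortized cost of a unitary & $N^{2-o(1)}$ & $O(n^9)$ & $\Omega(n)$\\\hline
\end{tabular}
\end{table}

\section{A Construction for Diagonal Unitaries and States}\label{sec:diag}

Let $W=2^w$, and consider the diagonal unitary with entries $e^{\ii\theta(x)}$, where the \emph{address} $x$ ranges over $\{0,1\}^w$. Its $r$-th tensor power multiplies $\ket{x_1,\dots,x_r}$ by $\exp(\ii\sum_l\theta(x_l))$. We will store integer combinations of the angles $\theta(x)$, and write the required sum as a sum of \emph{distinct} stored symbols. This is the recovery property of a multiset batch code~\cite{IKOS04}, over the integers and with all recovery coefficients equal to one.

A Boolean circuit can be run reversibly with constant overhead, and run backwards after the phase has been applied. We therefore describe only the forward computations. They work on lists of $t\le2^{O(w)}$ records of $O(w)$ bits, padded to a fixed length by dummy records. Sorting such a list takes $t\,w^{O(1)}$ gates. So does scanning it with $O(w)$ bits of memory and $w^{O(1)}$ work per record.

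We begin with distinct symbols.

\begin{lemma}\label{lem:distinct}
Let $\varphi_1,\dots,\varphi_T$ be real, $T\ge2$, and put $\varphi_0=0$. There is a circuit of size $O(T+t\log^3T)$ that multiplies $\ket{a_1,\dots,a_t}$ by $\exp(\ii\sum_l\varphi_{a_l})$ whenever $0\le a_l\le T$ and the nonzero $a_l$ are distinct.
\end{lemma}
\begin{IEEEproof}
We use the method of Bernstein and Vazirani~\cite{BV97}. Apply Hadamard gates to $T+1$ ancillas, indexed by $0,\dots,T$. By Lemma~\ref{lem:known}(3), multiply each basis state $\ket z$ of these ancillas by $(-1)^{z_{a_1}+\dots+z_{a_t}}$. Apply Hadamard gates again. For $a\ge1$, ancilla $a$ is now $1$ exactly when $a$ occurs in the list. Apply $\diag(1,e^{\ii\varphi_a})$ to ancilla $a$ for each $a$, and undo the preceding steps.
\end{IEEEproof}

The addresses will be the edges of a graph whose small subgraphs are sparse.

\begin{lemma}\label{lem:graph}
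For integers $V\ge1$ and $B\ge2$, there is a $B$-regular bipartite multigraph with $V$ vertices on each side, in which every set of $v$ vertices, $1\le v\le V/(32B^2)$, spans fewer than $2v$ edges.
\end{lemma}
\begin{IEEEproof}
Match the $VB$ left half-edges to the $VB$ right half-edges uniformly at random. The probability that some set of $v$ vertices spans at least $2v$ edges is at most
$$\binom{2V}{v}\binom{vB}{2v}\Big(\frac vV\Big)^{2v}\le\Big(\frac{e^3B^2v}{2V}\Big)^v<3^{-v}.$$
These bounds sum to less than one.
\end{IEEEproof}

At each vertex we use parities along the lines of a plane. This is a familiar way to obtain disjoint recovery sets; see, e.g.,~\cite{FVY15}, and~\cite{BRSL26} for row and column parities of phase tables.

\begin{construction}\label{con:code}
Let $q\ge2$ be a power of two, let $w'$ be the power of two in $[w,2w)$, and assume that $w'q^2\le W$. Take $w'$ disjoint copies of the graph of Lemma~\ref{lem:graph} with $B=q^2$ and $V=W/(w'q^2)$. Identify their $W$ edges with the addresses, so that the first $\log w'$ bits of an address name the copy. At each vertex, label the $q^2$ incident edges by the points of $\F_q^2$, in the same way in all copies.

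Each vertex has eight identical \emph{banks}. A bank stores $-\theta(y)$ for each of the $q^2$ points $y$, and $\theta(L)=\sum_{y\in L}\theta(y)$ for each of the $q^2$ non-vertical lines $L$. There are $2W/q^2$ vertices, and hence $32W$ stored symbols.
\end{construction}

If $L_1,\dots,L_c$ are distinct non-vertical lines through a point $x$, then
\begin{equation}\label{eq:recover}
c\,\theta(x)=\sum_{i=1}^c\Big(\theta(L_i)+\sum_{y\in L_i\setminus\{x\}}(-\theta(y))\Big).
\end{equation}
The lines meet only at $x$, so the right side is a sum of $cq$ distinct symbols of one bank.

\begin{lemma}\label{lem:digit}
There is an absolute constant $c_0$ with the following property. Let $w\ge2$ and $m\ge1$, and let $q\ge2$ be a power of two with $mq^6w^{c_0}\le W$. Then a circuit of size $O(W)$ multiplies $\ket{x_1,c_1,\dots,x_m,c_m}$ by $\exp(\ii\sum_lc_l\theta(x_l))$ whenever $0\le c_l<q$ and the addresses $x_l$ with $c_l>0$ are distinct.
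\end{lemma}
\begin{IEEEproof}
Take $c_0\ge8$, so that Construction~\ref{con:code} applies and $V\ge64mB^2$. First find the two ends of each requested edge and its labels there. This is a lookup in a fixed table with $W/w'$ entries of $O(w)$ bits. By Lemma~\ref{lem:known}(3), applied once for each bit, it costs $O(W+mw^4)$ gates.

Next we give each edge with $c_l>0$ a private bank at one of its ends. This is done in rounds. Let $X$ be the set of such edges that have no bank yet. Call a vertex \emph{light} if it meets at most eight edges of $X$, and \emph{heavy} otherwise. If $X\ne\varnothing$, there are fewer than $|X|/4$ heavy vertices. By Lemma~\ref{lem:graph}, applied in each copy, they span fewer than $|X|/2$ edges. Each edge of $X$ that has a light end chooses the first such end, and takes the bank numbered by its rank among the edges of $X$ there. A light vertex loses all its edges in this round, so no bank is ever taken twice. Each round at least halves $|X|$, and it consists of a constant number of sorts and scans. After $w+1$ rounds all edges have banks.

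For each edge $x_l$, use the first $c_l$ slopes in~\eqref{eq:recover} and list the positions of the symbols that occur. Apply Lemma~\ref{lem:distinct} with $T=32W$ and $t=mq^2$. The total size is $O(W)+mq^2w^{O(1)}$, which is $O(W)$ if $c_0$ is large enough.
\end{IEEEproof}

Large multiplicities are handled digit by digit. Few addresses have a large multiplicity, and this lets the digits grow quickly in length.

\begin{theorem}\label{thm:diag}
For all $w,r\ge1$ and $0<\varepsilon\le1$, with an absolute implied constant,
$$MD(w,r)=O\big(\log(2/\varepsilon)\,(W+rW^\varepsilon w^{c_0})\big).$$
\end{theorem}
\begin{IEEEproof}
Put $r_0=\lfloor W^{1-\varepsilon}/(64w^{c_0})\rfloor$. If $r_0=0$, then $W<64W^\varepsilon w^{c_0}$ and we implement the copies separately. Otherwise $w\ge2$ and $W/r_0\le128W^\varepsilon w^{c_0}$. By splitting the copies into $\lceil r/r_0\rceil$ groups, it suffices to obtain size $O(W\log(2/\varepsilon))$ for $r\le r_0$.

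Compute the list of distinct input addresses $x$ with their multiplicities $\mu(x)$, in order of decreasing multiplicity. This costs $r\,w^{O(1)}=O(W)$ gates, after enlarging $c_0$ if necessary. Define
$$a_0=0,\qquad k_j=\Big\lfloor\frac{a_j+\varepsilon w}{6}\Big\rfloor+1,\qquad a_{j+1}=a_j+k_j,\qquad q_j=2^{k_j},$$
and let $J$ be the first index with $2^{a_J}>r$. Since $a_j+\varepsilon w\ge(7/6)^j\varepsilon w$, we have $J=O(\log(2/\varepsilon))$. Write $\mu(x)=\sum_{j<J}2^{a_j}\mu_j(x)$ with $0\le\mu_j(x)<q_j$.

Only the first $m_j=\lfloor r/2^{a_j}\rfloor$ records can have $\mu_j(x)\ne0$. Moreover,
$$m_jq_j^6\le r2^{-a_j}\cdot2^{a_j+\varepsilon w+6}=64rW^\varepsilon\le W/w^{c_0}.$$
Lemma~\ref{lem:digit}, for the angles $2^{a_j}\theta(x)$, therefore supplies the phase of the $j$-th digits with $O(W)$ gates. The product of these $J$ phases is the required one.
\end{IEEEproof}

\begin{corollary}\label{cor:program}
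If a unitary or a state has a program of length $\ell$ and volume at most $S$, where $S\ge2$, then for $0<\varepsilon\le1$ its $r$-th tensor power has a circuit of size
$$O\big(\log(2/\varepsilon)\,(S+r\ell S^\varepsilon\log^{c_0}S)\big).$$
\end{corollary}
\begin{IEEEproof}
Run $r$ copies of the program side by side. Repeat each elementary gate $r$ times, and apply Theorem~\ref{thm:diag} to each diagonal gate.
\end{IEEEproof}

Lemma~\ref{lem:programs}(2) with $h=0$ and Theorem~\ref{thm:lower} now determine the exponent for states.

\begin{corollary}\label{cor:states}
$MS(n,r)=O\big(\log(2/\varepsilon)\,(N+rN^\varepsilon n^{c_0+1})\big)$ for $0<\varepsilon\le1$. For fixed $\gamma\ge0$ and $r=\lfloor N^\gamma\rfloor$, each of $MS(n,r)$ and $MD(n,r)$ is $O(N)$ if and only if $\gamma<1$.
\end{corollary}

\section{A Construction for General Unitaries}\label{sec:general}

To go beyond $N$ copies we need a program of volume $O(N^2)$ that is much shorter than $N$. As in~\cite{Liu26,BRSL26}, we multiply block-sparse factors that are close to the identity. Those papers obtain approximations from product formulas. Our factors come from an exact elimination, and the main task is to show that all of them are close to the identity.

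The first lemma implements one factor. It combines the Frobenius norm encoding of~\cite{KP17} with one amplification step, which is also how the factors are amplified in~\cite{BRSL26}.

\begin{lemma}\label{lem:near}
A multiplexor with $h$ select qubits and $j$ data qubits, whose blocks satisfy $\|G_y-I\|_F\le1$, has a program of length $O(j)$ and volume $O(2^{h+2j})$.
\end{lemma}
\begin{IEEEproof}
All operations below are selected by $y$, which we omit. Write $(G-I)\ket x=\rho_x\ket{u_x}$ with $\rho_x\ge0$ and unit vectors $u_x$, and put $\tau=(1-\sum_x\rho_x^2)^{1/2}$. Use a two-qubit flag and two registers of $j$ qubits. Lemma~\ref{lem:programs}(2) gives programs of the stated length and volume for unitaries $P_1,P_2$ with
\begin{align*}
P_1\ket0\ket x\ket0&=\tfrac1{\sqrt2}\big(\ket0\ket x\ket{u_x}+\ket1\ket x\ket x\big),\\
P_2\ket0\ket0\ket{x'}&=\tfrac1{\sqrt2}\Big(\ket0\sum_x\rho_x\ket x+\ket1\ket{x'}+\tau\ket2\ket0\Big)\ket{x'}.
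\end{align*}
The inner product of the second vector with the first is $(\rho_x\langle x'|u_x\rangle+\langle x'|x\rangle)/2=G_{x'x}/2$. Hence $P_2^\dagger P_1$, followed by a swap of the two registers, satisfies the hypothesis of Lemma~\ref{lem:oaa}.
\end{IEEEproof}

The elimination is a block version of the Givens array of Gentleman and Kung~\cite{GK81}. We place an identity matrix above the target, so that the pivots are well conditioned from the start.

\begin{construction}\label{con:givens}
Let $n\ge20$, $M=2^{\lfloor n/2\rfloor-8}$ and $K=N/M$. Given $U\in\mathrm U(N)$, put $X=U/\sqrt3$ and divide the $2N\times N$ matrix $\binom IX$ into $M\times M$ blocks. It has $K$ \emph{upper} and $K$ \emph{lower} block rows.

Perform passes $i=1,\dots,K$. In pass $i$, do the following for $j=1,\dots,K$. Let $P$ be the current block $(j,j)$ of the upper half, let $Y$ be the current block $(i,j)$ of the lower half, and put $T=YP^{-1}$. Multiply the pair consisting of upper row $j$ and lower row $i$ on the left by
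$$G_{ij}=\begin{pmatrix}(I+T^\dagger T)^{-1/2}&(I+T^\dagger T)^{-1/2}T^\dagger\\-(I+TT^\dagger)^{-1/2}T&(I+TT^\dagger)^{-1/2}\end{pmatrix}.$$
Let $Q\in\mathrm U(2N)$ be the product of these $K^2$ operations.
\end{construction}

By the singular value decomposition of $T$, the matrix $G_{ij}$ is unitarily similar to a direct sum of plane rotations, by angles $\phi$ whose tangents are the singular values of $T$. It replaces $Y$ by zero and $P$ by $(I+T^\dagger T)^{1/2}P$. By induction, $P$ is always invertible with $\|P^{-1}\|\le1$, the upper half stays block upper triangular, and the blocks already eliminated stay zero. Since $4(1-\cos\phi)\le2\tan^2\phi$ for $0\le\phi<\pi/2$,
\begin{equation}\label{eq:angle}
\|G_{ij}-I\|_F\le\sqrt2\,\|T\|_F\le\sqrt2\,\|Y\|_F.
\end{equation}

At the end the lower half is zero, and the upper half $R$ satisfies $R^\dagger R=I+X^\dagger X=\frac43I$. Thus $\Omega=\frac{\sqrt3}2R$ is unitary and block triangular, so it is block diagonal. We obtain
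\begin{equation}\label{eq:half}
Q^\dagger\begin{pmatrix}\Omega\\0\end{pmatrix}=\begin{pmatrix}\frac{\sqrt3}2I\\[2pt]\frac12U\end{pmatrix}.
\end{equation}

We next bound $Y$ by an explicit function of $U$. Subscripts such as $<i$ denote ranges of blocks of the original matrix $X$. Define
$$\Lambda_{ij}=X_{ij}-X_{i,<j}\,(I+Z^\dagger Z)^{-1}Z^\dagger X_{<i,j},\qquad Z=X_{<i,<j},$$
where the second term is zero if $i=1$ or $j=1$.

\begin{lemma}\label{lem:schur}
The block $Y$ eliminated by $G_{ij}$ satisfies $\|Y\|_F\le\|\Lambda_{ij}\|_F$.
\end{lemma}
\begin{IEEEproof}
Let $R$ be the upper half at the start of pass $i$, and let $X_{<i}$ consist of the first $i-1$ block rows of $X$. The earlier passes give $R^\dagger R=I+X_{<i}^\dagger X_{<i}$. Let $v$ be the $N\times M$ matrix with blocks
$$v_{<j}=-(I+Z^\dagger Z)^{-1}Z^\dagger X_{<i,j},\qquad v_j=I,\qquad v_{>j}=0.$$
Then $(R^\dagger Rv)_{<j}=(I+Z^\dagger Z)v_{<j}+Z^\dagger X_{<i,j}=0$. As $R^\dagger$ is block lower triangular with invertible diagonal blocks, $(Rv)_{<j}=0$.

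Multiply the current matrix on the right by $v$. At the start of the pass, the first $j-1$ upper blocks of the product are zero and its lower block $i$ is $\Lambda_{ij}$. The operations $G_{i1},\dots,G_{i,j-1}$ act unitarily on these $j$ blocks. After them, the lower block $i$ of the product has Frobenius norm at most $\|\Lambda_{ij}\|_F$. That block equals $Y$, because lower row $i$ is then zero in the columns before $j$.
\end{IEEEproof}

Call $U$ \emph{good} if $\|G_{ij}-I\|_F\le1$ for all $i,j$.

\begin{lemma}\label{lem:good}
For $n\ge20$, every unitary in $\mathrm U(N)$ is a product of two good unitaries.
\end{lemma}
\begin{IEEEproof}
Let $U$ be Haar distributed. The matrices $X_{ij}$, $X_{i,<j}$, $Z^\dagger$ and $X_{<i,j}$ are contractions and are $1$-Lipschitz functions of $U$ in the Frobenius norm. The matrix $(I+Z^\dagger Z)^{-1}$ is a contraction and is $2$-Lipschitz, by the identity $A^{-1}-B^{-1}=A^{-1}(B-A)B^{-1}$. Hence $\Lambda_{ij}$ is $6$-Lipschitz.

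Negating block row $i$ of $U$ preserves Haar measure and negates $\Lambda_{ij}$, so $\E\Lambda_{ij}=0$. By Lemma~\ref{lem:known}(5), the real and imaginary parts of each entry have second moment at most $\int_0^\infty2e^{-Nu/432}\,du=864/N$. Since $M^2\le2^{-16}N$,
$$\E\|\Lambda_{ij}\|_F^2\le1728M^2/N<1/16.$$
A second application of Lemma~\ref{lem:known}(5) gives $\Pr[\|\Lambda_{ij}\|_F\ge1/2]\le e^{-N/6912}$. For $n\ge20$ we have $K^2e^{-N/6912}<1/2$. By~\eqref{eq:angle} and Lemma~\ref{lem:schur}, the good unitaries have Haar measure greater than $1/2$.

Now fix any $U_0$. Both $U$ and $U^\dagger U_0$ are Haar distributed, so with positive probability both are good. Their product is $U_0$.
\end{IEEEproof}

\begin{theorem}\label{thm:general}
Every $n$-qubit unitary has a program of length $O(n\sqrt N)$ and volume $O(N^2)$. Therefore, for $0<\varepsilon\le1$,
$$MU(n,r)=O\big(\log(2/\varepsilon)\,(N^2+rN^{1/2+\varepsilon}n^{c_0+1})\big).$$
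\end{theorem}
\begin{IEEEproof}
By Lemmas~\ref{lem:known}(1) and~\ref{lem:good}, we may assume that $n\ge20$ and that $U$ is good. Group the operations $G_{ij}$ into $2K-1$ layers according to $s=i+j$. Operations in one layer act on disjoint block rows. Two operations that share a block row have the same $i$ or the same $j$, so they keep their order. Hence $Q$ is the product of the layers.

Write a basis state of $\C^{2N}$ as $\ket{b,u,x}$, where $b$ names the half, $u$ the block row modulo $K$, and $x$ the position in the block. For layer $s$, replace $u$ by $s-u$ in the lower half, using $O(n)$ elementary gates. The layer becomes a multiplexor with select register $u$ and data register $(b,x)$, each of whose blocks is some $G_{ij}$ or the identity. By Lemma~\ref{lem:near}, it has a program of length $O(n)$ and volume $O(KM^2)$. We then undo the replacement. Thus $Q$ has a program of length $O(nK)$ and volume $O(K^2M^2)=O(N^2)$.

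By Lemma~\ref{lem:programs}(1), $\Omega$ has a program of length $O(M)$ and volume $O(KM^2)$. Apply $\Omega$, then $Q^\dagger$, and then flip $b$. By~\eqref{eq:half}, Lemma~\ref{lem:oaa} applies with the single ancilla $b$. Since $K$ and $M$ are $\Theta(\sqrt N)$, this proves the first claim. The second follows from Corollary~\ref{cor:program} with $\varepsilon/2$ in place of $\varepsilon$.
\end{IEEEproof}

Taking $\varepsilon$ to be a small constant, or $\varepsilon=1/n$, gives the following.

\begin{corollary}\label{cor:general}
For every fixed $\gamma<3/2$ and all $r\le N^\gamma$, we have $MU(n,r)=O(N^2)$. For $n\ge2$ and $r\le N^{3/2}/n^{c_0+1}$, we have $MU(n,r)=O(N^2\log n)$.
\end{corollary}

\section{A Polynomial Bound on the Amortized Cost}\label{sec:amortized}

When $r$ tends to infinity the volume no longer matters, and only the length and the width do. This follows from the classical idea of sorting the requests together with the table.

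\begin{lemma}\label{lem:sort}
If $r\le2^w$, then $MD(w,r)=O(w^22^w)$.
\end{lemma}
\begin{IEEEproof}
Add one marker record for each of the $2^w$ addresses. Sort all records by address, placing each marker after the inputs equal to it, and write on each record its position. Sort again to bring the markers to the front in order. The gaps between their recorded positions give all multiplicities $\mu(x)$ in binary, at fixed locations. Apply $\diag(1,e^{\ii2^b\theta(x)})$ to bit $b$ of $\mu(x)$, for all $x$ and $b$, and uncompute. By Lemma~\ref{lem:known}(4) there are $O(w2^w)$ comparators, each of size $O(w)$.
\end{IEEEproof}

It remains to find exact programs of polynomial length and width. We follow the recursion of~\cite{OAI26}. It removes a small fraction of the coordinates by closing them in a feedback loop, labels them by Fourier frequencies, and makes a single multiplexed call in the smaller dimension. That reduction is approximate. Here we keep only the first-order terms of its encodings, average over random permutations, and use convexity to obtain an exact identity.

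\begin{definition}
Let $1\le k<d\le N$, and identify $\C^d$ with the span of $\ket0,\dots,\ket{d-1}$. A \emph{folding} is a linear map $J:\C^d\to\C^N\otimes\C^{d-k}$ of the form
$$J\ket{\pi(x)}=\begin{cases}\ket0\ket x,&0\le x<d-k,\\ \ket x\ket{\gamma_x},&d-k\le x<d,\end{cases}$$
where $\pi$ is a permutation and the $\gamma_x$ are unit vectors. A $d\times d$ matrix is \emph{reducible} if it equals
\begin{equation}\label{eq:reducible}
J_2^\dagger\,(H^{\otimes n}\otimes I)\Big(\sum_{t\in\{0,1\}^n}\ket t\bra t\otimes F_t\Big)(H^{\otimes n}\otimes I)\,J_1
\end{equation}
for some foldings $J_1,J_2$ and some contractions $F_t$ on $\C^{d-k}$.
\end{definition}

\begin{lemma}\label{lem:reduce}
Let $\delta=k/d<1/2$. For every $d\times d$ contraction $T$, the matrix $(1-4\delta^2)T$ is a convex combination of at most $2d^2+1$ reducible matrices.
\end{lemma}
\begin{IEEEproof}
Let $\cK$ be the convex hull of the reducible matrices. It is compact, and it is invariant under multiplication on either side by permutation matrices. Every vector of norm at most one is a convex combination of unit vectors. Hence $\cK$ also contains the matrices~\eqref{eq:reducible} in which the $\gamma_x$ only have norm at most one.

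\noindent\textbf{Step 1: an element of $\cK$.}
Let $V=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ be unitary, with $D$ of size $k\times k$. For a diagonal unitary $Z$ and $0<\rho<1$, put
$$F(Z)=A+\rho BZ(I-\rho DZ)^{-1}C=A+\sum_{l\ge1}\rho^lBZ(DZ)^{l-1}C.$$
If $y=(I-\rho DZ)^{-1}Cx$, then $V\binom x{\rho Zy}=\binom{F(Z)x}{y}$. So $\|F(Z)x\|^2=\|x\|^2-(1-\rho^2)\|y\|^2$, and $F(Z)$ is a contraction. Define
$$\Phi(Z)=\begin{pmatrix}I\\Z^\dagger B^\dagger\end{pmatrix}F(Z)\begin{pmatrix}I&C^\dagger Z^\dagger\end{pmatrix}.$$
Let $\Sigma_t=\diag\big((-1)^{t\cdot x}\big)_{d-k\le x<d}$. In~\eqref{eq:reducible}, take both permutations to be the identity and take $F_t=F(Z\Sigma_t)$. Take the vectors $\gamma_x$ of $J_1$ to be the columns of $C^\dagger Z^\dagger$, and those of $J_2$ to be the columns of $BZ$. The result is $N^{-1}\sum_t\Phi(Z\Sigma_t)$. Averaging over $Z$ with independent uniform phases shows that $\E\,\Phi(Z)\in\cK$.

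Only terms with equally many factors $Z$ and $Z^\dagger$ survive this average. Put $G=B^\dagger B=I-D^\dagger D$ and $G'=CC^\dagger=I-DD^\dagger$, and let $\diag(\cdot)$ denote the diagonal part of a matrix. Then
$$\E\,\Phi(Z)=\begin{pmatrix}A&\rho B\diag(G')\\ \rho\diag(G)\,C&\rho^2\,\E[Z^\dagger GZDZG'Z^\dagger]\end{pmatrix}.$$
Entry $(i,j)$ of the last expectation is $\sum_{a,b}G_{ia}D_{ab}G'_{bj}\,\E[\bar z_iz_az_b\bar z_j]$. It equals $G_{ii}D_{ij}G'_{jj}$, plus $G_{ij}D_{ji}G'_{ij}$ if $i\ne j$. Letting $\rho\to1$, we conclude that
\begin{equation}\label{eq:element}
(I-\Delta_1)V(I-\Delta_2)+R\in\cK.
\end{equation}
Here $\Delta_1=0\oplus\diag(D^\dagger D)$ and $\Delta_2=0\oplus\diag(DD^\dagger)$. The matrix $R$ is zero except for the off-diagonal entries of its lower right block, where $R_{ij}=(D^\dagger D)_{ij}D_{ji}(DD^\dagger)_{ij}$.

\noindent\textbf{Step 2: every unitary is close to $\cK$.}
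We have $|D_{ji}|\le1$, $(D^\dagger D)^2\preceq D^\dagger D$ and $(DD^\dagger)^2\preceq DD^\dagger$. With $i,j$ ranging over the last $k$ coordinates, the Cauchy--Schwarz inequality gives
$$|u^\dagger Rv|\le\Big(\sum_{i,j}|u_i|^2|(D^\dagger D)_{ij}|^2\Big)^{1/2}\Big(\sum_{i,j}|(DD^\dagger)_{ij}|^2|v_j|^2\Big)^{1/2}\le(u^\dagger\Delta_1u)^{1/2}(v^\dagger\Delta_2v)^{1/2}.$$
The last expression also bounds $|u^\dagger\Delta_1V\Delta_2v|$, because $0\preceq\Delta_1,\Delta_2\preceq I$.

Given a unitary $U$, apply~\eqref{eq:element} to $V=PUQ$, where $P$ and $Q$ are independent uniformly random permutation matrices. Undoing the permutations and averaging, we find that $\cK$ contains
$$U-\E[P^\dagger\Delta_1P]\,U-U\,\E[Q\Delta_2Q^\dagger]+\E[P^\dagger(\Delta_1V\Delta_2+R)Q^\dagger].$$
Given $P$, each entry of $V$ has mean squared modulus $1/d$, so the mean of $\Delta_1$ is $0\oplus\delta I$. Averaging over $P$ gives $\E[P^\dagger\Delta_1P]=\delta^2I$. In the same way $\E[Q\Delta_2Q^\dagger]=\delta^2I$. Now apply the two bounds above to $Pu$ and $Q^\dagger v$, for fixed unit vectors $u,v$, and use Cauchy--Schwarz on the expectation. This shows that the last term has norm at most $2\delta^2$. Hence $\cK$ contains a matrix within $4\delta^2$ of $U$ in operator norm.

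\noindent\textbf{Step 3: exactness.}
Let $Y$ be any $d\times d$ matrix, with trace norm $\|Y\|_1$, and choose a unitary $U$ with $\tr(Y^\dagger U)=\|Y\|_1$. By Step 2,
$$\max_{E\in\cK}\operatorname{Re}\tr(Y^\dagger E)\ge(1-4\delta^2)\|Y\|_1\ge\operatorname{Re}\tr\big(Y^\dagger(1-4\delta^2)T\big).$$
No real linear functional separates $(1-4\delta^2)T$ from $\cK$, so this matrix lies in $\cK$. Carath\'eodory's theorem bounds the number of terms.
\end{IEEEproof}

\begin{theorem}\label{thm:amortized}
Every $n$-qubit unitary has a program of length and width $O(n^3)$. Therefore,
$$MU(n,r)\le2^{O(n^3)}+O(n^9r),\qquad\text{and}\qquad\lim_{r\to\infty}\frac{MU(n,r)}r=O(n^9).$$
\end{theorem}
\begin{IEEEproof}
Put $d_0=N$. While $d_i\ge8n$, put $k_i=\lfloor d_i/(8n)\rfloor$, $d_{i+1}=d_i-k_i$ and $\delta_i=k_i/d_i$. Let $L$ be the first index with $d_L<8n$. We have $1/(16n)\le\delta_i\le1/(8n)$ and $\sum_i\delta_i\le\ln(d_0/d_L)\le n$. Hence $L\le16n^2$, and the numbers $\alpha_i=\prod_{i\le l<L}(1-4\delta_l^2)$ satisfy $\alpha_0\ge1-4\sum_l\delta_l^2\ge1/2$.

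We prove the following claim by downward induction on $i$. For every $h$ and every family $(T_y)_{y\in\{0,1\}^h}$ of $d_i\times d_i$ contractions, there is a program $Q_i$, acting on $h$ select qubits, $n$ data qubits and some further qubits, such that
$$\bra{y',x',0}Q_i\ket{y,x,0}=\alpha_i\,\langle y'|y\rangle\,(T_y)_{x'x}\qquad(x,x'<d_i).$$
Its length and the number of further qubits are $O(n(L-i+1))$, independently of $h$.

For $i=L$, pad $T_y$ with zeros to order $2^j$, where $j=\lceil\log d_L\rceil$. A contraction is the upper left block of a unitary of twice its order. Lemma~\ref{lem:programs}(1) thus gives a program of length $O(2^j)=O(n)$ with one further qubit.

For $i<L$, Lemma~\ref{lem:reduce} gives $(1-4\delta_i^2)T_y=\sum_sp_{y,s}E_{y,s}$, where $s$ has $2n+2$ bits, $p_{y,\cdot}$ is a probability distribution, and $E_{y,s}$ has the form~\eqref{eq:reducible} with contractions $F_{y,s,t}$. Add a register for $s$ and an $n$-qubit label register for $t$.

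A folding selected by $(y,s)$ extends to a unitary that has a program of length $O(n)$. Indeed, Lemma~\ref{lem:programs}(3) lets us send $\ket0\ket{\pi(x)}$ to $\ket0\ket x$ for $x<d_{i+1}$, and to $\ket x\ket0$ for $d_{i+1}\le x<d_i$. These images are distinct. By Lemma~\ref{lem:programs}(2) we then prepare $\gamma_x$ when the label is $x\ge d_{i+1}$, and act as the identity when the label is zero.

The program $Q_i$ first prepares $\sum_s\sqrt{p_{y,s}}\ket s$. It then applies, in order, the extension of $J_1$, Hadamard gates on the label, the program $Q_{i+1}$ for the family $(F_{y,s,t})$, Hadamard gates on the label, and the inverse of the extension of $J_2$. Finally it undoes the preparation of $s$. Both foldings have their data part in $\C^{d_{i+1}}$, so only the matrix elements of $Q_{i+1}$ given by the induction hypothesis occur. The resulting block is $\alpha_{i+1}\sum_sp_{y,s}E_{y,s}=\alpha_iT_y$. We have added $O(n)$ gates and qubits, and the claim follows.

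Apply the claim with $i=0$, $h=0$ and the contraction $U/(2\alpha_0)$, and then apply Lemma~\ref{lem:oaa}. This gives a program for $U$ of length $O(n^3)$ and width $w=O(n^3)$. By Lemma~\ref{lem:sort}, a group of at most $2^w$ copies costs $O(n^3w^22^w)$ gates. Using $\lceil r/2^w\rceil$ groups proves the bound. The limit exists because $MU(n,r)$ is subadditive in $r$.
\end{IEEEproof}

\section{Conclusions and Problems for Future Research}\label{sec:conclude}

The amortized exact cost of every unitary is polynomial in the number of qubits. For states and diagonal unitaries, the number of copies available at the worst-case cost of one has exponent exactly $1$ in $N$. For general unitaries we proved that this exponent is at least $3/2$, but we did not determine it. The following questions remain.
\begin{enumerate}
\item Is $MU(n,\lfloor N^\gamma\rfloor)=O(N^2)$ for every fixed $\gamma<2$?
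\item Do $2^{O(n)}$ copies suffice for a polynomial cost per copy? Where does the amortized cost lie between $\Omega(n)$ and $O(n^9)$?
\item Can the factor $\log(2/\varepsilon)$ in Theorem~\ref{thm:diag} be removed? Can the small leading constants of~\cite{Kre23} be kept for exponentially many copies?
\end{enumerate}

\end{document}
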